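\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}

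\title[The Nash Conjecture with One Terminal Point]{The Nash Conjecture for Threefolds with One Terminal Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed connected $3$-manifold is the real locus of a projective threefold which is birational to $\PP^3$ over $\RR$ and has at most one singular point, a terminal cyclic quotient singularity of odd index. By a theorem of Koll\'ar, the singular point cannot be avoided in general. In particular, the three-dimensional Nash conjecture, which is false for smooth projective varieties, is true for terminal projective varieties and for projective orbifolds.

The proof realizes every topological flop by the inverse of a terminal flip (the Antiflip Theorem). The curve to be replaced is drawn through the existing singular point, so singularities do not accumulate. Projectivity is obtained by blowing up a center without real points on an auxiliary non-normal surface.
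\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Nash (1952) conjectured that every closed connected $n$-manifold is diffeomorphic to the real locus of a smooth projective variety birational to $\PP^n$ over $\RR$ (\cite{Nash}; we follow the formulation in \cite{Kol02}). For surfaces this contradicts a theorem of Comessatti \cite{Com}. In dimension three it was disproved by Koll\'ar \cite{Kol98,Kol99}, who showed that very few orientable manifolds occur. By a theorem of Viterbo and Eliashberg, no hyperbolic $3$-manifold occurs \cite{Kha}.

The three-dimensional statement becomes true if one of its requirements is abandoned. Koll\'ar \cite{Kol02} proved it for smooth proper algebraic spaces, which need not be projective. Benedetti and Marin \cite{BM} proved it for singular varieties. Their models are obtained by collapsing surfaces onto circles and are singular along curves.

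This leaves the question of how singular a projective rational model has to be. The natural test case is the class of terminal singularities, the smallest class in which the minimal model program can be run. Koll\'ar's restrictions come from running this program over $\RR$, through terminal threefolds whose canonical class is Cartier along the real locus. Do any restrictions survive for all terminal threefolds?

We show that none does, and that a single terminal point is enough (Theorem~\ref{main}).

\subsection{Related Work}

The topological form of the conjecture is due to Akbulut--King \cite{AK} and Benedetti--Marin \cite{BM} in dimension three, and to Mikhalkin \cite{Mik} in general. See \cite{Man} for a survey and \cite[Chapter~19]{Ben} for the singular models.

The closest earlier work is \cite{Kol02}, and we follow its plan, which goes back to \cite{BM}: one realizes a representative of each class of $3$-manifolds modulo topological flops, and then one realizes the flops. We take three devices from \cite{Kol02}. A M\"obius band is encoded by a subbundle $\cO(-1)$ of the normal bundle of a rational curve. Positivity is gained by composing with a self-map of the line. Excess positivity is removed by blowing up curves without real points.

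The flops in \cite{Kol02} cannot be projective in general. The new ingredients here are their replacement by weighted antiflips, the construction of a projective contraction, and the use of orbifold curves through the singular point.

\subsection{Topological Flops and the Antiflip Theorem}

A \emph{topological flop} is a Dehn surgery whose new meridian bounds a M\"obius band in the old solid torus. We work with a class of projective rational threefolds, called \emph{models} (Definition~\ref{model}). Each model has at most one singular point, which is terminal, and its real locus is a closed connected $3$-manifold.

\begin{theorem}[Antiflip Theorem]\label{antiflip}
Let $X$ be a model, and let $M$ be obtained from $X(\RR)$ by a topological flop. Then there is a model $X^+$ with $X^+(\RR)$ homeomorphic to $M$.
\end{theorem}

Most of the paper is devoted to this statement. If the singular point of $X$ has index $b$, the construction runs as follows:
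\begin{itemize}
\item The M\"obius band is approximated by an orbifold rational curve $C$ through the singular point, together with a subbundle $\cO(-1)$ of its normal bundle.
\item The subbundle is integrated to an algebraic surface $S$ containing $C$.
\item A hypersurface section of $S$ without real points is blown up. The normal bundle of $C$ becomes $\cO(-1)\oplus\cO(-r)$ with $r$ large and odd, and $C$ becomes contractible to a point of a quasi-projective variety.
\item The curve is replaced by its antiflip. The old singular point disappears, and one point of index $r$ appears.
\end{itemize}

\subsection{Complex conjugation and odd weights}

The local model is the standard toric flip given by the action of $\Gm$ on $\bA^4$ with weights
\[
(1,\ b,\ -1,\ -r).
\]
Odd roots are homeomorphisms of $\RR$. Hence for odd $b$ and $r$ its effect on real points is that of the ordinary flop, which has weights $(1,1,-1,-1)$. We are therefore free to take $r$ as large as projectivity requires, at no topological cost.

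\section{Main Theorems}

Varieties, algebraic spaces and morphisms are defined over $\RR$ unless otherwise stated.

\begin{theorem}[Terminal Nash theorem]\label{main}
For every closed connected $3$-manifold $M$ there is a normal projective threefold $X$ such that:
\begin{enumerate}
\item $X$ is birational to $\PP^3$ over $\RR$;
\item $X(\RR)$ is homeomorphic to $M$;
\item $X$ has at most one singular point, counting both real and complex points;
\item this point is real and of type $\frac1b(1,-1,c)$, with $b$ odd and $\gcd(b,c)=1$.
\end{enumerate}
In particular, $X$ is terminal and $\QQ$-factorial.
\end{theorem}

\begin{theorem}[Orbifold Nash theorem]\label{orbifold}
Every closed connected smooth $3$-manifold is diffeomorphic to the real locus of a smooth proper Deligne--Mumford stack which is birational to $\PP^3$, has a projective coarse space, and has at most one point with nontrivial stabilizer.
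\end{theorem}

By \cite{Kol98}, ``at most one'' cannot be replaced by ``no'' in either theorem. The proof gives no bound on $b$, and we make no claim in higher dimensions.

\subsection{Odd points and models}

\begin{definition}
Let $b\ge1$ be odd. A real point $p$ of a threefold $X$ is an \emph{odd point of index $b$} if $(X,p)$ and $(\bA^3/\mu_b,0)$ have a common \'etale neighborhood with residue field $\RR$, where
\[
\zeta\cdot(z_1,z_2,z_3)=(\zeta z_1,\ \zeta^{-1}z_2,\ \zeta^cz_3),\qquad \gcd(b,c)=1.
\]
\end{definition}

For $b=1$ this is a smooth point. Odd points are terminal \cite[\S5]{Reid}.

Conjugation is an involution, so it fixes a point of every conjugation-stable $\mu_b$-orbit in $\CC^3$. This point is unique, because the action is free off the origin and $\mu_b(\RR)=1$. Thus
\[
\RR^3\longrightarrow(\bA^3/\mu_b)(\RR)
\]
is a homeomorphism. Similarly, an isomorphism of two such analytic germs has $b$ lifts to $\CC^3$, and if the isomorphism is real then so is one of the lifts.

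Suppose that $X$ is smooth away from an odd point. Then $X(\RR)$ is canonically a smooth manifold. It is the real locus of the smooth stack $\cX$ which equals $[\bA^3/\mu_b]$ near $p$ and $X$ elsewhere. In general we use calligraphic letters for stacks and the corresponding roman letters for their coarse spaces.

\begin{definition}\label{model}
A \emph{model} of index $b$ is a projective threefold $X$ with an odd point $p$ of index $b$ such that:
\begin{enumerate}
\item $X\setminus\{p\}$ is smooth and $X(\RR)$ is connected;
\item some open set $U\subset X\setminus\{p\}$ is isomorphic to an open subspace of a smooth proper algebraic space $Y$ birational to $\PP^3$, with
\[
\dim(Y\setminus U)\le1,\qquad \dim\,(X\setminus U)(\RR)\le1.
\]
\end{enumerate}
\end{definition}

A smooth projective rational threefold with connected real locus is a model of index $1$, for any real point $p$. Condition (2) supplies rational curves in the smooth locus.

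\subsection{Topological flops}

Let $B$ be an embedded M\"obius band in a $3$-manifold which is orientable along the center circle $K$ of $B$. The \emph{topological flop along $B$} is the Dehn surgery along $K$ whose new meridian is $\partial B$. Equivalently, the old and new meridians have intersection number $\pm2$ \cite[3.5]{Kol02}. In particular, the inverse of a topological flop is a topological flop.

\begin{theorem}[Benedetti--Marin {\cite{BM}; see \cite[2.6 and 3.9]{Kol02}}]\label{BM}
Every closed connected $3$-manifold is obtained by finitely many topological flops from one of the following:
\begin{enumerate}
\item an iterated blow-up of $S^3$ along points and simple closed curves;
\item the torus bundle over $S^1$ with monodromy $A_0=\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$.
\end{enumerate}
\end{theorem}

\section{Weighted Antiflips}

\subsection{The weighted line}

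Let $\cP=[(\bA^2\setminus0)/\Gm]$, where the coordinates $t_0,t_1$ have weights $1,b$ and $b$ is odd. The point $\infty=\{t_0=0\}$ has stabilizer $\mu_b$. Every other complex point has trivial stabilizer and ideal sheaf $\cO(-b)$. We use the following facts.
\begin{itemize}
\item Every vector bundle on $\cP$ is a sum of line bundles $\cO(j)$, since graded reflexive modules over $\RR[t_0,t_1]$ are free.
\item $H^0(\cO(j))$ consists of the forms of weighted degree $j$, and $H^1(\cO(j))=0$ exactly when $j\ge-b$.
\item $\cP(\RR)=(\RR^2\setminus0)/\RR^*$ is a circle, over which $\cO(j)$ is a M\"obius band exactly when $j$ is odd.
\end{itemize}
We call a bundle $\bigoplus\cO(j_i)$ \emph{positive} if all $j_i\ge b$. Equivalently, its twist by $\cO(-2b)$ has no $H^1$. This is an open condition in families.

\subsection{The local model}

Let $r>b$ be odd and prime to $b$. Let $\Gm$ act on $\bA^4$ with coordinates $(t_0,t_1,x,y)$ of weights $(1,b,-1,-r)$. Put $t=(t_0,t_1)$ and
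\[
\cT^-=[\{t\ne0\}/\Gm],\quad \cT^+=[\{(x,y)\ne0\}/\Gm],\quad T=\Spec\RR[t_0,t_1,x,y]^{\Gm}.
\]
The morphisms $T^\mp\to T$ are projective and birational. They contract only the curves $C^-=\{x=y=0\}$ and $C^+=\{t=0\}$. The canonical bundle of either stack is $\cO(r-b)$, so
\begin{equation}\label{proj}
T^-=\Proj\bigoplus_{m\ge0}\cO_T(mK_T),\qquad T^+=\Proj\bigoplus_{m\ge0}\cO_T(-mK_T).
\end{equation}

\begin{lemma}\label{local}
The variety $T^+$ has exactly one singular point, an odd point of index $r$. The manifold $T^+(\RR)$ is the topological flop of $T^-(\RR)$ along the M\"obius band $\{y=0\}$.
\end{lemma}

\begin{proof}
The chart $x\ne0$ of $T^+$ is $\bA^3$. The chart $y\neq0$ is $\bA^3/\mu_r$, where $(t_0,x,t_1)$ have weights $(1,-1,b)$.

The real loci are the quotients of the corresponding open subsets of $\RR^4$ by $\RR^*$. Replacing $t_1,y$ by $t_1^{1/b},y^{1/r}$, we may assume that the weights are $(1,1,-1,-1)$. The solid tori
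\[
\{|t|=1,\ |(x,y)|\le1\}/\pm1,\qquad \{|t|\le1,\ |(x,y)|=1\}/\pm1
\]
have the same boundary, and their complements are identified. The boundary curve $y=0$ bounds a M\"obius band in the first and a meridian disc in the second.
\end{proof}

\subsection{Recognition of the local model}

\begin{proposition}\label{recognition}
Let $V$ be a three-dimensional algebraic space, smooth away from an odd point $p$ of index $b$. Let $\cC\simeq\cP$ be a closed substack of $\cV$ through $p$ whose normal bundle is an extension
\[
0\to\cO(-1)\to\cN\to\cO(-r)\to0,
\]
with $r>b$ odd and prime to $b$. Assume that:
\begin{enumerate}
\item either $r=3$, or the completion $\widehat\cV$ along $\cC$ contains a smooth divisor $\widehat\cS\supset\cC$ tangent to the subbundle $\cO(-1)$;
\item there is a proper birational morphism $V\to\overline V$ to a normal algebraic space whose exceptional locus is $C$.
\end{enumerate}
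Then there is a projective birational morphism $V^+\to\overline V$ whose exceptional locus is a curve $C^+$, with $V^+\setminus C^+=V\setminus C$. The space $V^+$ is smooth away from one odd point of index $r$, and $V^+(\RR)$ is the topological flop of $V(\RR)$ along the M\"obius band defined by $\cO(-1)\subset\cN$.
\end{proposition}

\begin{proof}
Let $\cI$ be the ideal of $\cC$. The bundle $\cI^k/\cI^{k+1}$ is filtered by line bundles $\cO(j)$ with $j\ge k$. Hence
\begin{equation}\label{vanish}
H^1\bigl((\cI^k/\cI^{k+1})(m)\bigr)=0\qquad\text{for } k+m\ge-1.
\end{equation}
It follows that restriction identifies the Picard groups of $\widehat\cV$ and $\cP$. Let $\cL$ extend $\cO(1)$. By \eqref{vanish}, the coordinates $t_0,t_1$ lift to sections of $\cL$ and $\cL^b$.

The conormal sequence $0\to\cO(r)\to\cI/\cI^2\to\cO(1)\to0$ splits. By \eqref{vanish}, the generator of the summand $\cO(1)$ lifts to a section $x$ of $\cI\otimes\cL^{-1}$. The generator of $\cO(r)$ lifts to a section $y$ of $\cI\otimes\cL^{-r}$. For $r=3$ this again follows from \eqref{vanish}. Otherwise $\cO(\widehat\cS)\simeq\cL^{-r}$, and we take the equation of $\widehat\cS$.

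The four sections define a morphism $\widehat\cV\to\cT^-$ which induces isomorphisms of $\cC$ with $\cC^-$ and of their conormal bundles. So it identifies the two completions. By the theorem on formal functions, the complete local ring of $\overline V$ at the image of $C$ is that of $T$ at its vertex. By \cite[Corollary 2.6]{Art69}, these two points have a common \'etale neighborhood with residue field $\RR$.

Since $K_V\cdot C>0$, we have $V=\Proj\bigoplus\cO(mK_{\overline V})$. Put $V^+=\Proj\bigoplus\cO(-mK_{\overline V})$. By \eqref{proj}, the spaces $V$ and $V^+$ agree with $T^-$ and $T^+$ over the common neighborhood. The bundle $\cO(-1)\oplus\cO(-r)$ has only one subbundle isomorphic to $\cO(-1)$, so the two M\"obius bands correspond. Now apply Lemma~\ref{local}.
\end{proof}

\section{Orbifold Curves and M\"obius Bands}

In this section $(X,p)$ is a model of index $b$, with $U$ and $Y$ as in Definition~\ref{model}.

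\subsection{Approximation of knots}

We use the following theorem. The version with jets is \cite[Corollary 2.4]{BW}, combined with the tight approximation property of rational varieties proved in the same paper.

\begin{theorem}[Bochnak--Kucharz \cite{BK}]\label{BK}
Let $Z$ be a smooth projective variety, rational over $\RR$, and let $\gamma\colon\PP^1(\RR)\to Z(\RR)$ be a $C^\infty$ map. Then $\gamma$ is a $C^\infty$ limit of morphisms $\PP^1\to Z$ having the same $k$-jets as $\gamma$ at finitely many prescribed points, for any prescribed $k$.
\end{theorem}

Choose a birational morphism $Z\to Y$ with $Z$ smooth and projective. After removing from $U$ a closed set of dimension at most one, we may assume that $Z\to Y$ is an isomorphism over $U$.

We fix real analytic coordinates $z_1,z_2,z_3$ of weights $1,-1,c$ at $p$ such that the punctured $z_1$-axis lies over $U$ near the origin. This is achieved by subtracting from $z_2$ and $z_3$ general multiples of suitable powers of $z_1$. Since $X(\RR)$ is connected, every knot is isotopic to one which agrees with the $z_1$-axis near $p$.

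\begin{lemma}\label{knot}
Let $K\subset X(\RR)$ be a knot which agrees with the $z_1$-axis near $p$. There is a morphism $f\colon\cP\to\cX$, tangent to the $z_1$-axis at $f(\infty)=p$, such that $f^*T_\cX$ is positive and $f|_{\cP(\RR)}$ is arbitrarily $C^1$-close to a parametrization of $K$.
\end{lemma}

\begin{proof}
By general position we may assume that $K\setminus\{p\}\subset U$. Let $s=t_0$ be the coordinate in the chart $t_1=1$ of $\cP$, so that $u=s^b$ is a coordinate at $\infty$ on the coarse space $\PP^1$. Parametrize $K$ by a map $\gamma$ equal to $(s,0,0)$ near $\infty$. As a map to $X$, it is analytic in $u$ near $0$. By properness, it induces $C^\infty$ maps from $\PP^1(\RR)$ to $Z(\RR)$ and $Y(\RR)$. Call the latter $\gamma_Y$.

\smallskip
\noindent\textbf{Control at $\infty$.}
Embed $X$ in a projective space with coordinates $P_0,\ldots,P_N$, where $P_0(p)\ne0$. These extend from $U$ to sections of a line bundle on $Y$. Let $k-2$ be the order of $P_0\circ\gamma_Y$ at $u=0$.

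Suppose that morphisms $g\colon\PP^1\to Y$ send $\PP^1\setminus\{\infty\}$ into $U$, have the same $k$-jet at $\infty$ as $\gamma_Y$, and converge to $\gamma_Y$ in the $C^\infty$ topology. Dividing each $P_i\circ g$ by $u^{k-2}$, we see that the induced maps to $X$ converge to $\gamma$ and have the same $2$-jet at $\infty$. Choose $1\le c'\le b$ with $c'\equiv-c \pmod b$. The invariants $z_1^b$, $z_1z_2$ and $z_1^{c'}z_3$ pull back to $u\alpha(u)$, $u^3\beta(u)$ and $u^3\delta(u)$, where $\alpha\to1$ and $\beta,\delta\to0$. The formulas
\begin{equation}\label{lift}
z_1=s\,\alpha^{1/b},\qquad z_2=s^{3b-1}\beta\,\alpha^{-1/b},\qquad z_3=s^{3b-c'}\delta\,\alpha^{-c'/b}
\end{equation}
then lift $g$ to a morphism $f\colon\cP\to\cX$. These lifts converge to $\gamma$ in the $C^1$ topology.

\smallskip
\noindent\textbf{Choice of $g$.}
Fix distinct real points $a_1,\ldots,a_{k+3}\neq\infty$. Consider the complex morphisms $g\colon\PP^1\to Y$ for which
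\[
H^0(g^*T_Y)\longrightarrow\bigoplus_iT_{Y,g(a_i)}
\]
is not surjective. They form countably many algebraic families. By generic smoothness, their values $(g(a_i))_i$ lie in a countable union of proper closed subspaces of $Y^{k+3}$. Perturb $\gamma$ so that $(\gamma_Y(a_i))_i$ avoids this union.

Theorem~\ref{BK}, applied to $Z$, gives approximations $g$ of $\gamma_Y$ with the same values at the $a_i$ and the same $k$-jet at $\infty$. Every summand of $g^*T_Y$ has degree at least $k+2$, so $g^*T_Y(-(k+1)\infty)$ is ample. Hence the deformations of $g$ fixing its $k$-jet at $\infty$ form a smooth family, on which evaluation at any two points other than $\infty$ is a submersion.

Since $Y\setminus U$ has codimension at least two, a dense open part of this family sends $\PP^1\setminus\{\infty\}$ into $U$; compare \cite[II.3.7]{Kol96}. Replace $g$ by a nearby real member of this part, and let $f$ be its lift. The formulas \eqref{lift} depend holomorphically on parameters. Therefore $H^0(f^*T_\cX)$ surjects onto the sum of the fibers at $a_1$ and $a_2$. Each summand of $f^*T_\cX$ thus has two independent sections, so its degree is at least $b$.
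\end{proof}

\begin{lemma}\label{embedding}
Let $f\colon\cP\to\cX$ be an immersion at $\infty$, and let $f^*T_\cX$ be positive. Then $f$ has arbitrarily small real deformations which are closed embeddings. If $b>1$, they pass through $p$.
\end{lemma}

\begin{proof}
The stack of morphisms $\cP\to\cX$ is algebraic \cite{Ols06}. Near $f$ it is a smooth algebraic space, because $H^1(f^*T_\cX)=0$ and $f$ has no automorphisms. Nearby morphisms $g$ are immersions at $\infty$. If $b>1$, they consequently send $\infty$ to $p$ and identify the two stabilizers.

By positivity, evaluation at two distinct points $a,a'$ with trivial stabilizer is smooth, and so is evaluation of the $1$-jet at $a$. Each of the conditions
\[
g(a)=g(a'),\qquad dg(a)=0,\qquad g(a)=p
\]
has codimension three and involves at most two parameters. A general $g$ satisfies none of them, and is therefore a closed embedding. The real points near $f$ are Zariski dense in its component.
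\end{proof}

\subsection{Approximation of M\"obius bands}

The next statement is an orbifold version of \cite[Theorem 4.1]{Kol02}.

\begin{proposition}\label{band}
Let $B\subset X(\RR)$ be a M\"obius band along whose center $X(\RR)$ is orientable. There are a closed substack $\cC\simeq\cP$ of $\cX$, passing through $p$ if $b>1$, and an exact sequence
\begin{equation}\label{normal}
0\to\cO(-1)\to\cN_{\cC/\cX}\to\cO(a)\to0
\end{equation}
such that $T_\cX|_\cC$ is positive and the M\"obius band defined by $\cO(-1)$ is isotopic to $B$. The integer $a$ is odd and prime to $b$.
\end{proposition}

\begin{proof}
After an isotopy, the center of $B$ is the $z_1$-axis near $p$, and $B$ is the plane $z_3=0$ there. Choose $f$ by Lemma~\ref{knot}, and write $f^*T_\cX=\bigoplus\cO(j_i)$. Up to isotopy, $B$ is described by a continuous section $v_0$ of $f^*T_\cX(1)$ over $\cP(\RR)$ which is nowhere tangent to the curve and equals $\partial/\partial z_2$ at $\infty$. Since $z_2$ has weight $-1$, this value is $\mu_b$-invariant.

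Thus every value of $v_0$ is the value of a rational section which is regular along $\cP(\RR)$ and has a power of $t_0^{2b}+t_1^2$ as denominator. By a partition of unity and the Stone--Weierstrass theorem, $v_0$ is uniformly approximated by a section $(w_i/q)_i$, where $q$ is a positive power of $t_0^{2b}+t_1^2$ and $w_i$ is a form of degree $j_i+1+\deg q$.

Put $d=1+\deg q$. For real $\epsilon\ne0$ define
\[
\phi_\epsilon\colon\cP\to\cP,\qquad (t_0,t_1)\mapsto\bigl(t_0q,\ t_1q^b+\epsilon t_0^{bd}\bigr).
\]
The two forms have no common zero, and $\phi_\epsilon^*\cO(1)=\cO(d)$. The pullback of $T_\cX$ by $f\phi_\epsilon$ is positive, and
\[
v=(q^{j_i-1}w_i)_i\in\bigoplus H^0(\cO(dj_i+1))=H^0\bigl((f\phi_\epsilon)^*T_\cX(1)\bigr)
\]
is a global section. As $\epsilon\to0$, the map $\phi_\epsilon$ converges on $\cP(\RR)$ to the identity in the $C^\infty$ topology, and $v$ converges there to $(w_i/q)_i$. Fix a small $\epsilon$.

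By Lemma~\ref{embedding}, deform $f\phi_\epsilon$ slightly to a closed embedding with image $\cC$. The section $v$ deforms with it, since the relevant $H^1$ vanishes. We obtain a section of $\cN_{\cC/\cX}(1)$ without real zeros. This bundle has rank two and is generated by global sections away from the real point $\infty$. A small general perturbation of the section therefore has no zeros at all. This gives \eqref{normal} with the required band.

Comparing the weights at $\infty$ gives $a\equiv c\pmod b$. Finally, $\det T_\cX|_\cC=\cO(b+a)$ is orientable on the real circle, so $a$ is odd.
\end{proof}

\section{Projective Contraction of the Curve}

We keep the notation of Proposition~\ref{band}.

\subsection{An algebraic surface along the band}

A hypersurface of large degree through $C$ would give $C$ the wrong self-intersection. We construct the required surface by a parametrization instead.

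\begin{proposition}\label{surface}
After a small real deformation of $\cC$ and of the subbundle $\cO(-1)$, there is an integral surface $S\subset X$ containing $C$, with normalization $\nu\colon S^\nu\to S$, such that:
\begin{enumerate}
\item $S$ is smooth at the generic point of $C$, so that a unique curve $\widetilde C\subset S^\nu$ lies over $C$;
\item the branch of $S$ along $C$ defines a smooth divisor $\widehat\cS$ in the completion of $\cX$ along $\cC$, tangent to $\cO(-1)$;
\item there is a birational morphism $\sigma\colon S^\nu\to S'$ to a normal projective surface which contracts $\widetilde C$ and nothing else.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cS\subset\cT^-$ be the surface $y=0$. It is the total space of $\cO(-1)$ over $\cP$ and does not depend on $r$. The invariants $t_0x$ and $t_1x^b$ define a proper birational morphism $\cS\to\bA^2$, the weighted blow-up of the origin. Let $z$ be a coordinate on $\bA^1$. The conormal bundle of $\cP\times0$ in $\cS\times\bA^1$ is $\cO(1)\oplus\cO$.

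Let $v\in H^0(T_\cX|_\cC(1))$ induce the given subbundle. Choose $v'\in H^0(T_\cX|_\cC)$ generically independent of $v$ and of the tangent line of $\cC$. Extend the embedding $\cP\to\cX$ to the first-order neighborhood of $\cP\times0$, with derivatives $v$ and $v'$ in the directions $x$ and $z$. The obstructions to further extension lie in sums of the groups $H^1(T_\cX|_\cC(j))$ with $j\ge0$, which vanish. We obtain a morphism from the formal completion.

By Grothendieck's existence theorem for proper stacks \cite{Ols05} and Tannaka duality \cite{HR}, this morphism is algebraic over the complete local ring of $\bA^3$ at $0$. Artin approximation \cite[Theorem 1.12]{Art69} gives an affine \'etale neighborhood $(W,w_0)\to(\bA^3,0)$, with $w_0$ real, and a morphism
\[
G\colon(\cS\times\bA^1)\times_{\bA^3}W\longrightarrow\cX
\]
with the same first-order data. It is generically \'etale along $\cP\times w_0$.

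Let $\Lambda\subset W$ be the curve over the origin of $\bA^2$. Shrinking $W$, we assume that $W$ and $\Lambda$ are irreducible. The curves $C_w=G(\cP\times w)$ for $w\in\Lambda$ sweep out a surface. For real $w$ near $w_0$, they are small deformations of $C$, and the $x$-derivative of $G$ deforms the subbundle.

Choose a projective compactification $\overline W$ of $W$, and let $\Gamma\subset\overline W\times X$ be the closure of the graph of $G$. The morphism $\Gamma\to X$ is generically finite, so only finitely many curves of $X$ are images of surfaces in $\Gamma$. Choose a real $w$ near $w_0$ such that $C_w$ is not one of them, and replace $C$ by $C_w$.

Now only finitely many curves of $\Gamma$ map onto $C$. One of them is the fiber $w\times C$ of $\Gamma$ over $w$. The projection to $\overline W$ of each of the others contains a point different from $w$. Take a hypersurface section of $\overline W$ which misses these points, and which is smooth at $w$ and tangent there to $\{z=z(w)\}$. Let $S_0$ be its component through $w$, let $\Gamma_0\subset\Gamma$ be the strict transform of $S_0$, and let $S\subset X$ be the image of $\Gamma_0$.

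The map $S_0\to\bA^2$ is \'etale at $w$. On the corresponding pullback $\cS_0$ of $\cS$, the morphism $G$ is unramified along $\cP$ and embeds $\cP$. This gives (2). The proper morphism $\Gamma_0\to S$ has a single point over the generic point of $C$, and there it is unramified with trivial residue extension. So it is an isomorphism over a neighborhood of that generic point. This gives (1).

By Zariski's Main Theorem, a neighborhood of the exceptional curve in the coarse space of $\cS_0$ is open in $S^\nu$. Thus $\widetilde C$ contracts to a smooth point of a proper normal surface $S'$. If $A$ is an ample Cartier divisor on $S^\nu$, then $\sigma_*A$ is Cartier, and $\sigma^*\sigma_*A=A+\lambda\widetilde C$ with $\lambda>0$. By the Nakai--Moishezon criterion, $\sigma_*A$ is ample.
\end{proof}

\subsection{Functions on the surface}

The surface $S$ need not be normal, and other branches may cross $C$. We descend the contraction $\sigma$ by means of the conductor square, as in \cite{Fer}.

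\begin{lemma}\label{functions}
There are an open set $S^\circ\subset S$ containing $C$ and $S(\RR)$, and a morphism $F=(F_1,\ldots,F_m)\colon S^\circ\to\bA^m$ which is constant on $C$ and on no other irreducible complex curve.
\end{lemma}

\begin{proof}
Let $D\subset S$ and $D^\nu\subset S^\nu$ be the conductor subschemes. A function on $S^\nu$ descends locally to $S$ if and only if its restriction to $D^\nu$ descends to $D$. The set $D\cap C$ is finite. Choose a finite set $\Phi\subset D\setminus C$ of non-real closed points such that $D\setminus\Phi$ is affine.

The set
\[
\Omega=\sigma\nu^{-1}\bigl(S(\RR)\cup C\bigr)\subset S'(\CC)
\]
is contained in the union of $S'(\RR)$ and a semialgebraic set of real dimension at most one. It is disjoint from $\Phi'=\sigma\nu^{-1}(\Phi)$. There is an ample effective divisor $A$ on $S'$ which contains $\Phi'$ and misses $\Omega$. Indeed, a sum of squares of generators of the ideal of $\Phi'$, taken in large degree, has no real zeros. Vanishing at a given non-real point outside $\Phi'$ imposes two real conditions. So a small general perturbation vanishing on $\Phi'$ has no zeros in $\Omega$.

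Put $S^\circ=S\setminus\nu\sigma^{-1}(A)$ and $R=\cO(S'\setminus A)$. Let $J\subset R$ be the ideal of the scheme-theoretic image of $D^\nu$. All elements of $J$ descend to $S^\circ$. Generators of $J$, together with their products with generators of the algebra $R$, embed $\Spec R\setminus V(J)$. So these functions can all be constant only on $C$ and on curves in $D$.

Choose a function $g$ on $D\setminus\Phi$ which has finite fibers and vanishes to high order along $D\cap C$. The morphism $D^\nu\to S'$ is finite, and it is a closed embedding away from the point $\sigma(\widetilde C)$. Hence the pullback of $g$ belongs to $R/J$, provided the order of vanishing is high enough. Any lift to $R$ descends to $S^\circ$ and is nonconstant on every curve in $D\cap S^\circ$. Add this function to the list. All the functions come from $S'$, so they are constant on $C$.
\end{proof}

\subsection{A blow-up without real points}

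\begin{proposition}\label{contraction}
There is a projective birational morphism $X_1\to X$, with $X_1$ normal, which is an isomorphism over a neighborhood of $X(\RR)$ and has the following properties.
\begin{enumerate}
\item The strict transform $C_1$ of $C$ and the set $X_1(\RR)$ lie in an open set $V\subset X_1$ which is smooth away from $p$.
\item The divisor $\widehat\cS$ lifts isomorphically to the completion along $\cC_1\simeq\cP$. Its normal bundle restricts to $\cO(-r)$ on $\cC_1$, with $r>b$ odd and prime to $b$.
\item There is a projective birational morphism $V\to\overline V$ to a normal quasi-projective variety whose exceptional locus is $C_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ be a very ample line bundle on $X$. Then $H|_\cC=\cO(e)$, where $e$ is a positive multiple of $b$. Choose an ideal $\mathfrak d\supset\cI_S$ on $X$ with zero set $S\setminus S^\circ$ such that $\mathfrak d\cdot F_i\subset\cO_S$ for all $i$. Let $k$ be large and even.

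A sum of squares of generators of $\mathfrak d\otimes H^{k/2}$ has no real zeros. A small general perturbation $Q\in H^0(\mathfrak d\otimes H^k)$ still has none, and its divisor meets $C$ transversally at smooth points of $S$. The sections $QF_i$ on $S$ lift to sections $P_i\in H^0(X,H^k)$.

Consider the linear system spanned by $Q$, the $P_i$, and $H^0(\cI_S\otimes H^k)$. It embeds $X\setminus S$. Let $X_1$ be the normalization of its graph, let $\Psi\colon X_1\to\PP^N$ be the resulting morphism, and let $E\subset X_1$ be the preimage of $S\cap\{Q=0\}$. The morphism $X_1\to X$ is an isomorphism away from $E$, and $E$ has no real points.

Near $S^\circ$ the base ideal is $\cI_S+(Q)$. Near a point of $C\cap\{Q=0\}$ we are therefore blowing up a smooth curve which lies in $S$ and is transversal to $C$. This leaves $S$ unchanged and twists its normal bundle by the ideal of that curve. Hence (2) holds with
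\[
r=ke-a.
\]
Moreover, $C_1$ and $X_1(\RR)$ lie in $V_0=\Psi^{-1}(\bA^N)$, where $\bA^N$ is the chart on which the coordinate $Q$ does not vanish.

We claim that every complete irreducible complex curve $\Theta\subset V_0$ other than $C_1$ lies in $E$ and is disjoint from $C_1$. Such a curve is contracted by $\Psi$, so its image in $X$ is a curve, and this image must lie in $S$. If $\Theta\not\subset E$, the image meets $S^\circ$ and the functions $F_i=P_i/Q$ are constant on it. This contradicts Lemma~\ref{functions}. So $\Theta\subset E$.

Suppose that $\Theta$ meets $C_1$. The functions $P/Q$ with $P\in H^0(\cI_S\otimes H^k)$ vanish on $C_1$, hence on $\Theta$. Near the intersection point they cut out the strict transform of $S$, on which $P_i/Q=F_i$. This contradicts Lemma~\ref{functions} again, and the claim follows.

Let $\pi\colon V_0\to\overline V_0$ be the Stein factorization of $\Psi|_{V_0}$. It is birational and $\overline V_0$ is affine. Its fibers are connected. By the claim, $C_1$ is a full fiber, and the fiber through a real point outside $C_1$ is that point alone.

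Remove from $\overline V_0$ the closed set over which $E\cap V_0$ has positive-dimensional fibers. Remove also the image of the singular locus of $V_0\setminus\{p\}$; this locus is closed in $V_0$, lies in $E$, and misses $C_1$. Neither removed set meets $\pi(C_1\cup X_1(\RR))$. The remaining open set $\overline V$ and its preimage $V$ satisfy (1) and (3).
\end{proof}

\subsection{Proof of the Antiflip Theorem~\ref{antiflip}}

\begin{proof}
Let $B$ be the M\"obius band defining the flop. Apply Propositions~\ref{band}, \ref{surface} and \ref{contraction}, and then Proposition~\ref{recognition}. When $b=1$, any real point of $C_1$ serves as the odd point in the last of these. We obtain a quasi-projective threefold $V^+$, smooth away from one odd point, with $V^+(\RR)$ homeomorphic to $M$.

Choose a projective compactification $X^+$ of $V^+$. Only finitely many prime divisors of $X_1$ miss $V$. Their valuations have no center on $V^+$, since $V$ and $V^+$ are both proper over $\overline V$. After blow-ups with centers in $X^+\setminus V^+$, we may assume that all of them appear as divisors on $X^+$ \cite[Lemma 2.45]{KM}, and that $X^+$ is smooth along $X^+\setminus V^+$.

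A smooth real point of $X^+$ is a limit of real points of $V^+$. Since $V^+(\RR)$ is compact, $X^+(\RR)=V^+(\RR)$.

It remains to check condition (2) of Definition~\ref{model}. The map $X\dashrightarrow X^+$ contracts no divisor, and it is a local isomorphism at every real point outside $C$. Let $U^+\subset U\setminus C$ be the open set where it is a local isomorphism. Then $\dim(Y\setminus U^+)\le1$. The set $(X^+\setminus U^+)(\RR)$ consists of $C^+(\RR)$ and a subset of $(X\setminus U)(\RR)$, so it has dimension at most one.
\end{proof}

\section{The Exceptional Torus Bundle}

To start the induction in case (2) of Theorem~\ref{BM}, we need one more model. A nonprojective realization of this torus bundle is given in \cite[\S6]{Kol02}. We construct a projective threefold with one node, and then exchange the node for an odd point of index three.

\subsection{Torus bundles and flops}

\begin{lemma}\label{bundles}
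Let $A\in GL_2(\ZZ)$ have determinant $-1$ and order three modulo $2$. Then the torus bundles with monodromies $A$ and $A_0$ are related by topological flops.
\end{lemma}

\begin{proof}
After conjugation, $A\equiv A_0\pmod2$. Then $A^{-1}A_0$ lies in the level two subgroup of $SL_2(\ZZ)$, which is generated by $-1$, $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. Multiplying the monodromy by the square of a Dehn twist, or by its inverse, is a surgery with coefficient $\pm1/2$ along a curve in a fiber. This is a topological flop. So we can pass from $A$ to $A_0$ or to $-A_0$. Finally, $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ conjugates $A_0^{-1}$ to $-A_0$, so $A_0$ and $-A_0$ define homeomorphic manifolds.
\end{proof}

\subsection{A nodal del Pezzo fibration}

\begin{lemma}\label{nodal}
There is a projective rational threefold $\overline Y$ with a single singular point, an ordinary double point, and a small resolution $Y\to\overline Y$ by a real algebraic space, such that the exceptional curve is $\PP^1$ and $Y(\RR)$ is a torus bundle as in Lemma~\ref{bundles}.
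\end{lemma}

\begin{proof}
Let $\Sigma\subset(\PP^1)^3$ be the sextic del Pezzo surface
\[
\xi_1+\xi_2+\xi_3=\xi_1\xi_2\xi_3.
\]
Writing $\xi_i=\tan\theta_i$ identifies $\Sigma(\RR)$ with the torus $\sum\theta_i=0$ in $(\RR/\pi\ZZ)^3$. The cyclic permutation $\rho$ of the coordinates acts on $H_1(\Sigma(\RR),\ZZ)$ with determinant $1$ and with order three modulo $2$. The functions
\[
(x_0:x_1:x_2:x_3)=(\xi_1+\xi_2:\ 1-\xi_1\xi_2:\ \xi_1-\xi_2:\ 1+\xi_1\xi_2)
\]
exhibit $\Sigma$ as the blow-up of the quadric $x_0^2+x_1^2=x_2^2+x_3^2$ at the conjugate points $x_0=x_1=0$.

Let $\rho$ also act on $\PP^1$ by a rotation of order three. Choose a real point of $\PP^1$, a small Zariski neighborhood $\Delta$ of it, and a local parameter $\tau$. Over $\Delta$, consider the blow-up of
\begin{equation}\label{quadrics}
\tau^2x_0^2+x_1^2=x_2^2+x_3^2
\end{equation}
along $x_0=x_1=0$. Its only singular point is the node $\tau^2+x_1^2=x_2^2+x_3^2$ in the chart $x_0=1$. Its relative anticanonical bundle is relatively ample, being the restriction of $\cO(1,1)$ from $\PP^3\times\PP^1$. Over $\tau\ne0$, the substitution $x_0\mapsto\tau x_0$ identifies it with the constant family with fiber $\Sigma$.

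Use this family to replace the fiber of $\Sigma\times\PP^1$ over the chosen point, and use its transports by $\rho$ over the other two points of the orbit. The result is projective over $\PP^1$, since its relative anticanonical bundle is relatively ample, and $\ZZ/3$ acts on it. The action is free away from two non-real fibers. Take the quotient and resolve the singularities in those fibers to obtain $\overline Y\to\PP^1/\rho\simeq\PP^1$.

The generic fiber is a compactification of a two-dimensional algebraic torus, since $\rho$ is an automorphism of the group $\sum\theta_i=0$. It is rational over the function field of the base by \cite{Vos}. Hence $\overline Y$ is rational.

Let $Y$ be obtained by blowing up, \'etale locally at the node, the plane $\tau=x_2$, $x_1=x_3$. This resolves the family \eqref{quadrics} simultaneously. So $Y\to\PP^1$ is smooth along the real locus, and $Y(\RR)$ is a torus bundle. Its monodromy is the product of $\rho^{\pm1}$ and the transport $M_0$ from $\tau<0$ to $\tau>0$, computed in the constant trivialization.

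The group $H^1(\Sigma(\RR),\ZZ/2)$ is generated by the classes of two real line bundles, which extend over the smooth family. Hence $M_0\equiv1\pmod2$. Away from the node, the real fibers of \eqref{quadrics} are continuously oriented as the boundaries of the regions $\tau^2x_0^2+x_1^2\le x_2^2+x_3^2$ in $\PP^3(\RR)$. The substitution $x_0\mapsto\tau x_0$ preserves the orientation of $\PP^3(\RR)$ exactly when $\tau>0$. Hence $\det M_0=-1$.
\end{proof}

\subsection{Removing the node}

\begin{proposition}\label{torus}
There is a model of index three whose real locus is related by topological flops to the torus bundle with monodromy $A_0$.
\end{proposition}

\begin{proof}
Let $C\subset Y$ be the exceptional curve in Lemma~\ref{nodal}. Its normal bundle is $\cO(-1)^2$; fix a real summand $\cO(-1)$. We use \cite[Lemma 5.3]{Kol02}: a smooth proper rational algebraic space of dimension at least three contains a smooth proper real curve without real points which has prescribed tangents at prescribed pairs of conjugate points, and avoids a prescribed subset of codimension at least two not containing these points. This gives such a curve $D\subset Y$ which meets $C$ in exactly two conjugate points, transversally and in the direction of the chosen summand.

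Let $V$ be the blow-up of $D$, with exceptional divisor $E$. The strict transform $C_1$ of $C$ has normal bundle
\[
0\to\cO(-1)\to\cN\to\cO(-3)\to0.
\]
The conormal bundle is ample, so $C_1$ contracts to a point of an algebraic space $\overline V$ \cite[\S6]{Art70}, and $V\to\overline Y$ factors through $\overline V$. Proposition~\ref{recognition}, with $b=1$ and $r=3$, produces $V^+$. Its real locus is a topological flop of $Y(\RR)$.

We show that $-E^+$ is ample over $\overline Y$, where $E^+$ is the strict transform of $E$. The positive-dimensional fibers are curves. Away from the node they are fibers of $E$, on which $-E^+$ has degree $1$. Over the node we have $C^+$ and the strict transforms of the two fibers $\ell,\bar\ell$ of $E$ meeting $C_1$.

Since $E\cdot C_1=2$, the line bundles $\cO(-3E)$ and $\cO(-3E^+)$ correspond in the local model to $\cO(-6)$, which is ample on $C^+$. The curve $\ell$ meets $C_1$ in a direction outside the subbundle $\cO(-1)$. So along $\ell$ the coordinate $y$ vanishes to order one and $x$ vanishes to order at least one. It follows that $\ell^+$ passes through the point $x=0$ of $C^+$.

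At that point $\cO(-6)$ is generated by $y^2$. At $\ell\cap C_1$ it is generated by $t_i^{-6}$, where $t_i\ne0$. The ratio $(yt_i^3)^2$ has order two on $\ell$. Therefore
\[
-3E^+\cdot\ell^+=-3E\cdot\ell-2=1>0,
\]
and the same holds for $\bar\ell$. Thus $V^+$ is projective. It is a model, with $U=Y\setminus(C\cup D)$, and Lemma~\ref{bundles} completes the proof.
\end{proof}

\section{Proofs of the Main Theorems}

\subsection{Proof of the Terminal Nash Theorem~\ref{main}}

\begin{proof}
The sphere $S^3$ is the real locus of a smooth rational quadric. On a model of index one, every knot is isotopic to the real locus of a smooth rational curve, by Lemmas~\ref{knot} and~\ref{embedding}. Blowing up that curve, or a real point, induces the corresponding blow-up of the real locus. So every manifold in case (1) of Theorem~\ref{BM} is the real locus of a model. By Proposition~\ref{torus}, the manifold in case (2) is related by topological flops to the real locus of a model.

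Thus $M$ is obtained from the real locus of a model by finitely many topological flops. Applying Theorem~\ref{antiflip} once for each flop gives a model $X$ with $X(\RR)$ homeomorphic to $M$. It has all the required properties.
\end{proof}

\subsection{Proof of the Orbifold Nash Theorem~\ref{orbifold}}

\begin{proof}
Take the smooth stack $\cX$ associated with the threefold of Theorem~\ref{main}. Its real locus is a smooth $3$-manifold homeomorphic to $M$. Homeomorphic smooth $3$-manifolds are diffeomorphic.
\end{proof}

\section{Examples}

\begin{example}[Surgery on a knot]
The surgery with coefficient $1/2$ on a knot in $S^3$ is a topological flop. One application of Theorem~\ref{antiflip} to the quadric realizes the resulting homology sphere, with a singular point of type $\frac1r(1,-1,1)$. For the figure-eight knot this manifold is hyperbolic, so it has no smooth projective rational model \cite{Kha}.
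\end{example}

\begin{example}[Index two]
The parity of the index matters. The real locus of $\bA^3/\mu_2$, with weights $(1,1,1)$, is the image of $\RR^3\cup i\RR^3$. It consists of two cones over $\PP^2(\RR)$ with a common vertex, and it is not a manifold. In our construction the new index $ke-a$ is odd because $k$ is even and the real locus is orientable along the surgery circle.
\end{example}

\end{document}
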